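# The topological Ax–Lindemann theorem in arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a bounded symmetric domain and $\Gamma$ any lattice in its automorphism group. We determine where a complex subvariety leaving $X$ accumulates in $\Gamma\backslash X$. At every regular boundary point, the cluster set is the image of one orbit of an explicit subgroup, and there is a matching equidistribution theorem. We deduce a necessary and sufficient condition on $\Gamma$ for the Ax–Lindemann theorem to hold with the topological closure in place of the Zariski closure. It holds for all finite-volume ball quotients and in examples of arbitrarily high rank. For simple Shimura varieties satisfying it, we prove the existential closedness conjecture of Eterović and Zhao.

## 1. Introduction

Let $X\subset\mathbb C^n\subset\check X$ be a bounded symmetric domain, in its Harish-Chandra realization inside its compact dual. Let $G=\operatorname{Aut}(X)^0$, with Lie algebra $\mathfrak g$. Let $\Gamma\subset G$ be a lattice and $\pi:X\to S=\Gamma\backslash X$ the projection.

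For arithmetic $\Gamma$, the hyperbolic Ax–Lindemann theorem of Klingler–Ullmo–Yafaev [KUY] says that the image of an irreducible algebraic subvariety of $X$ has weakly special Zariski closure. Mok [Mo] treated non-arithmetic ball quotients. The topological closure is understood for complex tori, by Peterzil–Starchenko [PS]. For $S$, the best previous results are the following.

* Ullmo–Yafaev [UY] treat totally geodesic subvarieties, for arithmetic $\Gamma$. They note that the general case displays new phenomena, and leave it open.
* Labourie–Mozes [LM] prove that the closure is complex totally geodesic when $X$ is a ball and $\Gamma$ is cocompact. They give a counterexample for a product lattice and raise the question of higher rank.
* Aslanyan [As] proves density in powers of the modular curve for free varieties with a Zariski dense set of real points.

We treat all $X$ and all $\Gamma$. As in [LM], no algebraicity is needed.

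### The main theorem

Let $Z$ be a connected complex manifold and $\phi:Z\to\check X$ a holomorphic map. We say that $\phi$ *exits* $X$ if $\phi(Z)$ meets $X$ and is not contained in $X$. An example is a resolution of a positive-dimensional irreducible algebraic subvariety meeting $X$. Let $\Omega$ be any nonempty union of connected components of $\phi^{-1}(X)$. The *cluster set* at $s\in\partial\Omega$ is
$$\operatorname{Cl}(s)=\{\lim \pi\phi(z_k): z_k\in\Omega,\ z_k\to s\}\subset S.$$
Call $s$ *regular* if, near $s$, the set $\Omega$ is one side of a smooth real-analytic hypersurface which $\phi$ maps into a single $G$-orbit. Regular points are open and dense in $\partial\Omega$ (Lemma 3.1).

For $x\in X$, let $J_x\in\mathfrak g$ generate the circle of automorphisms acting on $T_xX$ by $e^{i\theta}$.

If $M\subset G$ is generated by unipotent one-parameter subgroups, its *hull* is the smallest closed connected subgroup $L\supset M$ with $\Gamma L$ closed. By Ratner's theorem, $\Gamma\backslash\Gamma L$ has an $L$-invariant probability measure $m_L$. For arithmetic $\Gamma$, the hull comes from the smallest $\mathbb Q$-subgroup containing $M$, and the sets $\pi(Lx)$ below are *real weakly special subvarieties* in the sense of [UY].

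**Theorem A.** *Let $\phi$ exit $X$, and let $\Sigma$ be a connected component of the set of regular points.*

1. *As $z\in\Omega$ tends to $s\in\Sigma$, the line $\mathbb RJ_{\phi(z)}$ converges to a nilpotent line $\nu(s)\subset\mathfrak g$. Let $M$ be the connected subgroup whose Lie algebra is generated by the lines $\nu(s)$, $s\in\Sigma$, and let $L$ be its hull.*
2. *As $z\to s$, the orbit $L\phi(z)$ converges in $L\backslash X$ to an orbit $Lx_s$, and*
$$\operatorname{Cl}(s)=\pi(Lx_s).$$
*This set is all of $S$ if and only if $L=G$.*
3. *Let $m_s$ be the image of $m_L$ under $\Gamma l\mapsto\pi(lx_s)$. Near each point of $\Sigma$ there are real-analytic coordinates $(s,y)\in\Sigma_0\times(-\epsilon,\epsilon)$, with $\Sigma_0$ open in $\Sigma$ and $\Omega=\{y>0\}$, with the following property. For every absolutely continuous probability measure $\lambda$ on $\Sigma_0$, the image of $\lambda$ under $s\mapsto\pi\phi(s,y)$ converges weakly to $\int m_s\,d\lambda(s)$ as $y\downarrow0$.*

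If $Z$ is compact and all boundary points are regular, the closure of $\pi\phi(\Omega)$ is therefore obtained by adding finitely many compact families of homogeneous sets. This is the analogue of the theorem of [PS].

### Consequences

A *geodesic subvariety* of $S$ is a closed set $\pi(Y)$, where $Y\subset X$ is complex totally geodesic and has finite volume modulo its stabilizer in $\Gamma$. For arithmetic $\Gamma$ these are the weakly special subvarieties.

A *disc* is a holomorphic totally geodesic embedding $\iota:\mathbb H\to X$, or its image. It is equivariant for a homomorphism $\rho:\mathrm{SL}_2(\mathbb R)\to G$, whose image we call the *group* of the disc. Two discs are *parallel* if they have the same group.

**Theorem B.**

1. *If $\phi$ maps a regular point into the Shilov boundary of $X$, then $\overline{\pi\phi(\Omega)}$ is a geodesic subvariety.*
2. *The following conditions on $\Gamma$ are equivalent.*
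   * *(i) For every $\phi$ exiting $X$, $\overline{\pi\phi(\Omega)}$ is a geodesic subvariety.*
   * *(ii) This holds for every rational curve $\phi:\mathbb P^1\to\check X$ exiting $X$.*
   * *(iii) The images in $S$ of any two parallel discs have the same closure.*

*These conditions hold for every lattice in the automorphism group of a ball. They hold for the unitary Shimura varieties attached to division algebras of odd prime degree over imaginary quadratic fields. They hold for the Hilbert modular variety of a field $k$ if and only if $k$ has no subfields other than $\mathbb Q$ and $k$. They fail for $\mathcal A_g$, $g\ge2$.*

For irreducible lattices, density is always the typical behaviour.

**Theorem C.** *Let $\Gamma$ be irreducible. There is a countable union $\mathcal E\subset\partial X$ of semialgebraic sets of real dimension at most $2n-2$ such that $L=G$ whenever $\phi(\Sigma)\not\subset\mathcal E$. For any $\phi$ and almost every $g\in G_{\mathbb C}$, if $g\phi$ exits $X$, then all its hulls equal $G$ and $\pi(g\phi(Z)\cap X)$ is dense in $S$.*

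Now let $S$ be a connected Shimura variety. Following [EZ], an irreducible subvariety $V\subset\check X\times S$ is *free* if its projection to $S$ lies in no proper weakly special subvariety and $\pi(\operatorname{pr}_1(V)\cap X)$ is Zariski dense. When the adjoint group is $\mathbb Q$-simple, the existential closedness conjecture of Eterović–Zhao says that a free $V$ with $\dim V\ge n$ meets the graph of $\pi$ in a Zariski dense subset of $V$.

They proved this when $V$ dominates $\check X$, and they studied products with a totally geodesic factor. For powers of the modular curve, Aslanyan [As] showed that the literal conjecture fails and proved a corrected form.

**Theorem D.** *Let $S$ be a connected Shimura variety with $\mathbb Q$-simple adjoint group. Let $V$ be free, with $\dim V\ge n$. Then $V\cap\operatorname{graph}(\pi)$ is Zariski dense in $V$ in each of the following cases:*

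* *(a) $S$ satisfies the conditions of Theorem B(2);*
* *(b) the map from a resolution of $V$ to $\check X$ has a regular boundary component with $L=G$.*

*In particular, the conjecture holds in full for all Shimura varieties uniformized by a ball and for all Hilbert modular varieties of prime dimension.*

By Theorem C, case (b) covers almost every $G_{\mathbb C}$-translate of $V$ that meets $X\times S$. We do not prove the conjecture in the remaining cases.

Two examples in §8 show why Theorem A takes its form. There is a rational curve whose image in $\mathcal A_2$ is not dense, although its closure has interior points. There is also a rational curve in $\mathbb H^2$ whose image under $j\times j$ has a closure of non-integer Hausdorff dimension. The second shows that no homogeneous description is possible at irregular points.

### Sources of the method

Chan–Mok [CM] proved that curves exiting $X$ are asymptotically totally geodesic. Comparing a curve with a disc and applying Ratner's theorem is the idea of [LM]. We refine this comparison to an exact differential equation, by a gauge normalization in the style of Drinfeld–Sokolov [DS].

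Section 4 follows Shah's scheme for expanding curves [Sh] (see also Yang [Y]) and the linearization method of [DM, MS]. The differential equation lets us identify the limit with no nondegeneracy hypothesis. The combination of Ratner's theorem, Ax–Schanuel and persistence of isolated solutions in §7 follows the approach of Gallinaro, [EZ] and [As].

## 2. Preliminaries

### Discs

Totally geodesic submanifolds are taken complete and connected, and $d$ is the Bergman distance. Given a disc $\iota$ with image $D$, put
$$o=\iota(i),\qquad b=\iota(0)\in\partial X,\qquad a_y=\rho(\operatorname{diag}(y^{1/2},y^{-1/2})).$$
Let $E,T,F\in\mathfrak g$ be the images of the standard upper triangular, diagonal and lower triangular generators of $\mathfrak{sl}_2$. Let $\mathfrak z$ be their centralizer. We have $\iota(z)=\exp(zE)b$ and $a_yb=b$. In a representation $W$ of $G$, write $W_j$ for the $j$-eigenspace of $T$. On it $a_y$ acts by $y^{j/2}$.

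Use Harish-Chandra coordinates centred at $o$. Then $X$ is convex and circled, and the stabilizer of $o$ acts linearly. Every complex totally geodesic submanifold through $o$ is the intersection of $X$ with a linear subspace. We use the following standard facts about the Peirce decomposition and the partial Cayley transform ([WK], [Lo], [AMRT, Ch. III]).

**(D1)** Discs form finitely many $G$-orbits, and every point of $\partial X$ is the endpoint $\iota(0)$ of a disc. Thus $\partial X$ is a finite union of $G$-orbits, which are semialgebraic.

**(D2)** We have $\mathfrak g=\bigoplus_{|j|\le2}\mathfrak g_j$. There is an open convex cone $\mathcal C\subset\mathfrak g_2$ containing $E$, on which a Lie subgroup of $G$ centralizing $T$ and fixing $b$ acts transitively.

**(D3)** The circle $\rho(\mathrm{SO}_2)$ acts on $\mathbb C^n=P_2\oplus P_1\oplus P_0$ with weights $2,1,0$, and $b\in P_2$. The differential of $a_y$ at $b$ is $y^{j/2}$ on $P_j$. The map $u\mapsto\exp(u)b$ is injective on $\mathfrak g_2\otimes\mathbb C$ and sends $\mathfrak g_2+i\mathcal C$ onto $X\cap P_2$.

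**(D4)** The transvections of $X'=X\cap P_0$ generate a semisimple group $G'$ without compact factors, which commutes with $\rho$. We have $X\cap(\mathbb Cb\oplus P_0)=D\times X'$, and the discs parallel to $D$ are the slices $D\times\{w\}$. Finally, $P_0=0$ exactly when $b$ lies in the Shilov boundary.

We record two consequences. Since $\iota$ is holomorphic, $J_o-\frac12(E-F)$ commutes with $T$ and $E+F$. Hence
$$J_o\in\tfrac12(E-F)+\mathfrak z.\tag{2.1}$$

Next, the infinitesimal action $\xi\mapsto\xi\cdot b$ is $a_y$-equivariant. So it sends $\mathfrak g_j$ into $P_j$ for $j\ge0$ and kills $\mathfrak g_{-1}\oplus\mathfrak g_{-2}$. The projection to $P_2$ maps $X$ into $X\cap P_2$, since it is an average of linear automorphisms of $X$. Compose it with the inverse of $u\mapsto\exp(u)b$. This gives a holomorphic map $\zeta$, defined near $b$, with
$$\zeta(b)=0,\qquad d\zeta_b(\xi\cdot b)=\xi_2,\qquad \operatorname{Im}\zeta(x)\in\mathcal C\ \text{ for }x\in X.\tag{2.2}$$

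### Homogeneous dynamics

Let $\mathcal H$ be the class of closed connected subgroups $H\subset G$ such that $\Gamma\cap H$ is a lattice in $H$ and the group generated by the unipotent one-parameter subgroups of $H$ is ergodic on $(\Gamma\cap H)\backslash H$. Let $p_H\in\bigwedge^{\dim H}\mathfrak g$ be a nonzero vector representing $\operatorname{Lie}H$. We use the following results ([R1], [R2], [DM]; see [MS]).

**(H1)** The class $\mathcal H$ is countable. For $H\in\mathcal H$, the set $\Gamma H$ is closed, and $\Gamma p_H$ meets each bounded set in a finite set.

**(H2)** If $M$ is generated by unipotent one-parameter subgroups, its hull $L$ belongs to $\mathcal H$, and $\overline{\Gamma M}=\Gamma L$.

**(H3)** Let $U$ be a unipotent one-parameter subgroup. Every ergodic $U$-invariant probability measure on $\Gamma\backslash G$ is a translate $m_Hg$, with $H\in\mathcal H$ and $gUg^{-1}\subset H$.

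We also use [KM, Proposition 3.4 and Lemma 3.1].

**(H4)** Fix a finite-dimensional space of real-analytic functions on an open interval. Each point has a neighbourhood and constants $C,\alpha>0$ such that
$$|\{t\in I':f(t)<\epsilon\sup\nolimits_{I'}f\}|\le C\epsilon^\alpha|I'|$$
for all subintervals $I'$ of that neighbourhood, all $\epsilon>0$, and all finite maxima $f$ of absolute values of functions in the space.

**Lemma 2.1.** *Let $L_0\subset L_1$ belong to $\mathcal H$, and suppose $\pi(L_0x)=\pi(L_1x)$. Then $L_0$ contains every connected semisimple subgroup $H\subset L_1$ without compact factors.*

*Proof.* The closed connected orbits $L_0x\subset L_1x$ have equal dimension, so they coincide. Thus $L_1/L_0$ is compact. The group $L_0$ is unimodular, so it fixes $p_{L_0}$, and $L_1p_{L_0}$ is bounded. A bounded polynomial is constant, so the unipotent one-parameter subgroups of $H$ fix $p_{L_0}$. Hence $H$ normalizes $L_0$. Its image in the compact Lie group $N_{L_1}(L_0)/L_0$ must be trivial. ∎

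## 3. A normal form at the boundary

**Lemma 3.1.** *Regular points are open and dense in the nonempty set $\partial\Omega$.*

*Proof.* Openness is clear. Let $s\in\partial\Omega$, so that $\phi(s)\in\partial X$. By convexity there is a linear form $\lambda$ with $\operatorname{Re}\lambda<\operatorname{Re}\lambda(\phi(s))$ on $X$. If $\phi$ mapped a neighbourhood of $s$ into $\overline X$, the maximum principle would make $\lambda\phi$ constant near $s$. This is impossible. So every ball around $s$ meets both $\Omega$ and the exterior of $\Omega$.

Take an analytic stratification of $Z$ compatible with the semianalytic set $\Omega$ and with the preimages of the $G$-orbits in $\partial X$. Since $\partial\Omega$ disconnects every ball around $s$, it has a stratum of codimension one meeting that ball. At a point of such a stratum, exactly one side lies in $\Omega$, by the first paragraph. That point is regular. ∎

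Near a point of $\Sigma$, choose real-analytic coordinates $s=(t,u)\in\mathbb R\times\mathbb R^{2\dim Z-2}$ on $\Sigma$ such that $i\partial_t$ points transversally into $\Omega$. Holomorphic continuation in $t$ gives real-analytic coordinates $(t+iy,u)$ on $Z$, in which $\Omega=\{y>0\}$. We shrink this chart as needed.

**Proposition 3.2.** *There are a disc and a real-analytic map $c(t,u)\in G$ such that*
$$\phi(t,u)=c(t,u)b,\qquad c^{-1}\partial_tc\in E+\mathfrak z+\mathfrak g_{-1}+\mathfrak g_{-2}.\tag{3.1}$$
*Moreover, uniformly as $y\downarrow0$,*
$$d\big(\phi(t+iy,u),\,c(t,u)a_yo\big)=O(y),\tag{3.2}$$
$$yJ_{\phi(t+iy,u)}\longrightarrow-\tfrac12\operatorname{Ad}(c(t,u))F.\tag{3.3}$$

*Proof.* By (D1) and regularity, we can write $\phi(t,u)=c(t,u)b$ with $c$ analytic. Suppress $u$, and put $A=c^{-1}\partial_tc=\sum A_j$.

Let $\lambda$ be a real linear form that is positive on $\mathcal C$. By (2.2), the holomorphic function
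$$z\mapsto\lambda\big(\zeta(c(t)^{-1}\phi(z))\big)$$
vanishes at $t$, has derivative $\lambda(A_2(t))$ there, and maps a small upper half-disc into $\mathbb H$. Its leading Taylor term must therefore be linear with positive coefficient. So $\lambda(A_2)>0$ for all such $\lambda$, which means $A_2\in\mathcal C$.

We may multiply $c$ on the right by analytic maps fixing $b$. Using (D2), we first arrange that $A_2=E$. Multiplication by $\exp\xi$, with $\xi(t,u)\in\mathfrak g_{-j}$ and $j\in\{1,2\}$, then adds $[E,\xi]$ to $A_{2-j}$ and leaves the higher components unchanged. Since
$$\mathfrak g_1=[E,\mathfrak g_{-1}],\qquad \mathfrak g_0=[E,\mathfrak g_{-2}]\oplus\mathfrak z,$$
we can arrange first $A_1=0$ and then $A_0\in\mathfrak z$. This proves (3.1).

Continue $c$ holomorphically in $t$, with values in $G_{\mathbb C}$. Then $\phi(z)=c(z)b$. The function $g(w)=a_y^{-1}c(t)^{-1}c(t+yw)a_y$ satisfies $g(0)=1$ and
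$$g^{-1}g'=y\operatorname{Ad}(a_y^{-1})A(t+yw)=E+O(y).$$
Hence, for bounded $w$,
$$a_y^{-1}c(t)^{-1}c(t+yw)a_y=\exp(wE)+O(y).\tag{3.4}$$
Take $w=i$ and apply both sides to $b$. We get $a_y^{-1}c(t)^{-1}\phi(t+iy)=o+O(y)$, which is (3.2).

It follows that $yJ_{\phi(t+iy)}=\operatorname{Ad}(c(t))\,y\operatorname{Ad}(a_y)(J_o+O(y))$. The operators $y\operatorname{Ad}(a_y)$ converge to the projection onto $\mathfrak g_{-2}$, so (2.1) gives (3.3). ∎

This proves Theorem A(1), with $\nu(s)=\mathbb R\operatorname{Ad}(c(s))F$. In particular $\nu$ is real-analytic on $\Sigma$.

For fixed $u$, solve $k^{-1}k'=A_0$ in the centralizer of $\rho$, and put $h=ck^{-1}$. Then $c\,a_y=h\,a_y\,k$ and $\operatorname{Ad}(h)F=\operatorname{Ad}(c)F$. Also
$$h^{-1}h'=E+B(t),\qquad B(t)\in\mathfrak g_{-1}\oplus\mathfrak g_{-2}.\tag{3.5}$$
Note that $[F,B]=0$, because $\mathfrak g$ has no weights below $-2$.

## 4. Equidistribution

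In this section, $h$ is an analytic solution of (3.5) on an open interval, $I$ is a compact subinterval of positive length, and $t_0\in I$. Let $\mathfrak m$ be the Lie algebra generated by the vectors $\operatorname{Ad}(h(t))F$, $t\in I$. By analyticity it does not depend on $I$. Let $M$ be the corresponding connected group and $L$ its hull.

**Lemma 4.1.** *For all $t$, we have $h(t)\rho(\mathrm{SL}_2(\mathbb R))h(t)^{-1}\subset M$ and $h(t)\in Mh(t_0)$.*

*Proof.* The first two derivatives of $\operatorname{Ad}(h)F$ are
$$\operatorname{Ad}(h)T\quad\text{and}\quad\operatorname{Ad}(h)(-2E+B_{-1}+2B_{-2}),$$
and they lie in $\mathfrak m$. The algebra $\operatorname{Ad}(h^{-1})\mathfrak m$ contains $T$, so it is graded. It therefore contains $E,T,F,B_{-1},B_{-2}$. In particular $h'h^{-1}\in\mathfrak m$. ∎

**Proposition 4.2.** *Let $\mu_y$ be the image of normalized Lebesgue measure on $I$ under $t\mapsto\Gamma h(t)a_y$. Then $\mu_y\to m_Lh(t_0)$ as $y\downarrow0$.*

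Replacing $h$ by $h\,h(t_0)^{-1}$ and conjugating $\rho$, we assume for the rest of the section that $h(t_0)=1$. Then $\rho(\mathrm{SL}_2(\mathbb R))\subset M$, and
$$\theta_y(t):=h(t)a_y\in M.$$
On each representation we use the maximum norm in a basis of weight vectors. The next lemma is the key point.

**Lemma 4.3.** *Let $W$ be a finite-dimensional real representation of $G$.*

1. *There is $\kappa>0$ such that $\sup_{t\in I}\|\theta_y(t)^{-1}v\|\ge\kappa\|v\|$ for all $v\in W$ and $0<y\le1$.*
2. *If $v$ is not fixed by $M$, this supremum tends to infinity as $y\downarrow0$.*

*Proof.* Put $w(t)=h(t)^{-1}v$, so that
$$w'=-(E+B)w.\tag{4.1}$$
Suppose $w(t)\in W_{\le0}$ for all $t\in I$. We claim that $w=w_0$ and $Fw=0$.

The weight $2$ part of (4.1) gives $Ew_0=0$. Hence $w_0$ is $\mathfrak{sl}_2$-invariant, and $Fw_0=0$. Let $j\ge1$, and assume that $w_{-l}=0$ for $0<l<j$. The weight $2-j$ part of (4.1) reads
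$$Ew_{-j}=-(w_0'+Bw_0)_{2-j}.$$
The right side is killed by $F$, because $Fw_0=0$ and $[F,B]=0$. In a finite-dimensional $\mathfrak{sl}_2$-module, $\ker F\cap\operatorname{im}E=0$, and $E$ is injective on negative weight spaces. So $w_{-j}=0$, and the claim follows by induction.

The equation $Fw=0$ says that every $\operatorname{Ad}(h(t))F$ kills $v$, so $M$ fixes $v$. Thus, if $v$ is not fixed by $M$, some $w(t)$ has a nonzero component of positive weight. This component is expanded by $a_y^{-1}$, which proves (2).

The claim also shows that the seminorm $v\mapsto\sup_I\|(h(t)^{-1}v)_{\ge0}\|$ is a norm. Since $a_y^{-1}$ does not contract $W_{\ge0}$, this proves (1). ∎

*Proof of Proposition 4.2.* Only finitely many representations occur below. After subdividing $I$, we may assume that (H4) holds for the matrix coefficients of $h^{-1}$ in all of them, on any prescribed dilate of $I$. It then applies to the functions $\|\theta_y(t)^{-1}v\|$, with constants independent of $y$ and $v$.

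**Step 1: there is no escape of mass.** Passing to a subgroup of finite index and projecting to factors, it suffices to treat an irreducible non-uniform lattice in a factor of $G$. Lemma 4.3 applies to representations of that factor.

Suppose the lattice is arithmetic. Up to compact factors and commensurability, its quotient maps properly into a space of unimodular lattices in some $\mathbb R^N$. Lemma 4.3(1) bounds $\sup_I\|\theta_y^{-1}v\|$ from below, uniformly over nonzero $v\in\bigwedge^j\mathbb Z^N$. This bound and (H4) are the two hypotheses of [KM, Theorem 5.2]. By that theorem, the proportion of $t\in I$ for which $\theta_y(t)^{-1}\mathbb Z^N$ has a nonzero vector shorter than $\epsilon$ is $O(\epsilon^\alpha)$, uniformly in $y$. Mahler's criterion gives tightness.

Otherwise the factor has rank one, by Margulis's arithmeticity theorem. By [GR], the cusps are described by a $\Gamma$-invariant set $\Delta$ of nonzero vectors in a representation, with two properties:

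* the sets $\{g:\|g^{-1}v\|<1\}$, for $v\in\Delta/\pm$, are disjoint;
* for each $\epsilon>0$, the set $\{\Gamma g:\|g^{-1}v\|\ge\epsilon\text{ for all }v\in\Delta\}$ is compact.

Norms on $\Delta$ are bounded below. So Lemma 4.3(1) gives $r\in(0,1)$ with $\sup_I\|\theta_y^{-1}v\|\ge r$ for all $v\in\Delta$ and $y\le1$. The components of the sets $\{t\in I:\|\theta_y(t)^{-1}v\|<r\}$ are disjoint intervals, on each of which the supremum is $r$. Summing (H4) over them shows that the proportion of $t$ with $\|\theta_y(t)^{-1}v\|<\epsilon r$ for some $v$ is at most $C\epsilon^\alpha$. This again gives tightness.

**Step 2: invariance.** Let $\mu$ be a limit of $\mu_y$ along a sequence $y\to0$. It is a probability measure supported on $\Gamma\backslash\Gamma L$. The computation (3.4), applied to $h$, gives
$$\theta_y(t+yw)=\theta_y(t)\big(\exp(wE)+O(y)\big),\qquad w\in\mathbb R.$$
Translating $I$ by $yw$ changes it by a set of measure $O(y)$. So $\mu$ is invariant under $U=\exp(\mathbb RE)$.

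For $H\in\mathcal H$, put
$$N(H)=\{g:gUg^{-1}\subset H\}=\{g:(g^{-1}p_H)\wedge E=0\}.$$
Suppose $\mu(\Gamma N(H))=0$ whenever $\dim H<\dim L$. By (H1) and (H3), almost every ergodic component of $\mu$ is then a homogeneous measure of dimension at least $\dim L$, supported on $\Gamma\backslash\Gamma L$. Such a measure equals $m_L$, so $\mu=m_L$.

**Step 3: there is no concentration on smaller orbits.** Suppose instead that $\mu(\Gamma N(H))>0$ for some $H\in\mathcal H$ with $\dim H<\dim L$. Take $H$ of least dimension, and write $p=p_H$. Choose a compact set $Q\subset N(H)$ with $\mu(\Gamma Q)>0$ that misses $\Gamma N(H')$ for all $H'\in\mathcal H$ of smaller dimension.

We first show that
$$g\in Q,\quad v\in\Gamma p,\quad (g^{-1}v)\wedge E=0\quad\Longrightarrow\quad v=\pm p.\tag{4.2}$$
Write $v=\gamma p$. The hull of $gUg^{-1}$ lies in both $H$ and $\gamma H\gamma^{-1}$. By the choice of $Q$, its dimension is at least $\dim H$. So $\gamma$ normalizes $H$. It also normalizes the lattice $\Gamma\cap H$, so it preserves Haar measure on $H$. This proves (4.2).

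Fix $\epsilon\in(0,1)$ and $r>\epsilon^{-1}\max_Q\|g^{-1}p\|$. For $\delta>0$, define the norm
$$|v|_*=\max(\|v\|/r,\ \|v\wedge E\|/\delta).$$
By (H1), only finitely many $v\in\Gamma p$ satisfy $\|g^{-1}v\|<r$ for some $g$ in a fixed compact neighbourhood of $Q\cup\{1\}$. Using (4.2), we can therefore choose $\delta$, and then an open neighbourhood $O$ of $Q$, so that:

* (a) for $g\in O$, we have $|g^{-1}p|_*<\epsilon$, and $|g^{-1}v|_*\ge1$ for all $v\in\Gamma p\setminus\{\pm p\}$;
* (b) if $v\in\Gamma p$ and $|v|_*<1$, then $v\wedge E=0$.

We claim that for small $y$, no $v\in\Gamma p$ satisfies $|\theta_y(t)^{-1}v|_*<1$ on all of $I$. By Lemma 4.3(1), such vectors lie in a finite set independent of $y$. By Lemma 4.3(2), for small $y$ such a vector $v=\gamma p$ is fixed by $M$. Since $\theta_y(t)\in M$, property (b) gives $v\wedge E=0$.

Thus $\operatorname{Lie}(\gamma H\gamma^{-1})$ is normalized by $M$ and contains $E$. It then contains $F$, and hence every $\operatorname{Ad}(h(t))F$. So $\gamma H\gamma^{-1}$ contains $M$, and therefore $L$. This contradicts $\dim H<\dim L$ and proves the claim.

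Let $I_y=\{t\in I:\theta_y(t)\in\Gamma O\}$. For $t\in I_y$, property (a) gives a vector $v\in\Gamma p$, unique up to sign, with $|\theta_y(t)^{-1}v|_*<1$. Let $I'$ be the component containing $t$ of the subset of $I$ where this inequality holds. By the claim, the supremum of $|\theta_y^{-1}v|_*$ on $I'$ is $1$. By (a), this function is less than $\epsilon$ on $I'\cap I_y$. So (H4) gives
$$|I'\cap I_y|\le C\epsilon^\alpha|I'|.$$
Every compact subset of $I_y$ has a finite cover by such intervals with multiplicity at most two. Hence $\mu_y(\Gamma O)\le2C\epsilon^\alpha$ for small $y$. Since $\Gamma O$ is open, $\mu(\Gamma Q)\le2C\epsilon^\alpha$. Letting $\epsilon\to0$ gives a contradiction. ∎

## 5. Proofs of Theorems A and C

*Proof of Theorem A.* Part (1) was proved in §3. Now $M$ and $L$ denote the groups attached to $\Sigma$. Work in the chart of §3, and put $x_s=c(s)o$.

Call $c(s)\iota$ the *osculating disc* at $s$. It passes through $x_s$ and has endpoint $\phi(s)$. By Lemma 4.1, its group lies in $M$. In particular $c(s)a_yo\in Lx_s$. By (3.2) and the continuity of $c$,
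$$d(\phi(z),Lx_s)\to0\quad\text{as }z\to s.$$
This is the convergence asserted in (2). The set $\pi(Lx_s)$ is closed, because $\Gamma L$ is closed and point stabilizers are compact. Hence $\operatorname{Cl}(s)\subset\pi(Lx_s)$.

For fixed $u$, let $L_u\subset L$ be the hull attached to the curve $t\mapsto(t,u)$. If $H\in\mathcal H$ is a proper subgroup of $L$, the condition $\nu(s)\subset\operatorname{Lie}H$ defines a proper analytic subset of $\Sigma$. Since $\mathcal H$ is countable, $L_u=L$ for almost every $u$.

Fix such a $u$. By (3.2), for $t$ in a short interval around $t_0$,
$$d\big(\phi(t+iy,u),\,h(t)a_yk(t_0)o\big)\le O(y)+d(k(t)o,k(t_0)o).$$
By Proposition 4.2, the distribution of $\pi(h(t)a_yk(t_0)o)$ on that interval tends to $m_{(t_0,u)}$. Subdividing into short intervals, we obtain
$$\int_I f(\pi\phi(t+iy,u))\,dt\longrightarrow\int_I\int f\,dm_{(t,u)}\,dt\qquad(f\in C_c(S)).$$
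Dominated convergence in $u$ proves (3) for Lebesgue measure on boxes. Approximation of densities in $L^1$ gives the general case.

Finally, apply (3) to a small box centred at $s$. The support of the limit measure contains $\pi(Lx_s)$. So $\pi(Lx_s)$ lies in the closure of $\pi\phi(O\cap\Omega)$ for every neighbourhood $O$ of $s$. This gives $\operatorname{Cl}(s)=\pi(Lx_s)$. The last assertion of (2) is Lemma 2.1 with $L_1=G$. ∎

*Proof of Theorem C.* For $H\in\mathcal H$ with $H\ne G$, let $\mathcal E_H$ be the set of endpoints of discs whose group lies in $H$. It is semialgebraic by (D1). Put $\mathcal E=\bigcup_H\mathcal E_H$. If $L\ne G$, the osculating discs show that $\phi(\Sigma)\subset\mathcal E_L$.

Suppose $\dim\mathcal E_H=2n-1$. Then $\mathcal E_H$ has interior in $\partial X$. So it contains an open subset of a regular boundary component $\Sigma$ of the identity map of $\check X$. Computing $\nu(b)$ along a disc ending at $b$ shows that $\nu(b)\subset\operatorname{Lie}H$ on this open set, and hence on all of $\Sigma$.

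But $\Sigma$ is $G$-invariant and $\nu$ is equivariant. So $H$ contains a nontrivial connected normal subgroup of $G$. Since $\Gamma$ is irreducible, $\Gamma H$ is dense, a contradiction. Thus $\dim\mathcal E_H\le2n-2$.

The map $(g,z)\mapsto g\phi(z)$ is a submersion from $G_{\mathbb C}\times Z$ to $\check X$. By Sard's theorem, for almost every $g$ the map $g\phi$ is transverse to all strata of all the sets $\mathcal E_H$. Then $(g\phi)^{-1}(\mathcal E)$ contains no real hypersurface. This proves the last assertion. ∎

## 6. Proof of Theorem B

**Lemma 6.1.** *Let $L$ be a closed connected subgroup containing $\rho(\mathrm{SL}_2(\mathbb R))G'$, in the notation of §2. Then $Lo$ is complex and totally geodesic. Moreover, $o$ lies in every $L$-invariant totally geodesic submanifold.*

*Proof.* The group $L$ contains a circle $R$ that fixes $o$ and has only positive weights on $T_oX$. If $P_0=0$, take $\rho(\mathrm{SO}_2)$. Otherwise, take a disc in $X'$ through $o$ that ends in the Shilov boundary of $X'$, with homomorphism $\rho'$. By (D3) and (D4), $\rho'(\mathrm{SO}_2)$ has nonnegative weights on $T_oX$ and positive weights on $P_0$. So $R=(\rho\rho')(\mathrm{SO}_2)$ works.

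The circle $R$ fixes no nonzero tangent vector at $o$. Therefore it fixes no other point of $X$ and no point of the visual boundary. If a totally geodesic submanifold is $R$-invariant, its nearest point to $o$ is fixed by $R$, so equals $o$. This proves the last assertion.

It also follows that $L$ lies in no proper parabolic subgroup. By the Borel–Tits theorem, its Zariski closure $\mathbf L$ is reductive. By Mostow's theorem on self-adjoint groups, $\mathbf L(\mathbb R)^0$ has a totally geodesic orbit $Y$, which must contain $o$. The centre of $\mathbf L(\mathbb R)^0$ commutes with $R$, so it fixes $o$. The derived algebra of $\mathbf L(\mathbb R)^0$ lies in $\operatorname{Lie}L$. Hence $Y=Lo$.

The generator of $R$ acts on $T_oX$ as $i$ times a positive operator. Multiplication by $i$ is therefore a real polynomial in this generator, and so preserves $T_oY$. By homogeneity, $Y$ is complex. ∎

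**Proof of (1), and of (iii)⇒(i).** Let $\Sigma$ be a regular boundary component. In case (1), choose it to map into the Shilov boundary. We claim that $L$ contains the group $G'$ of every osculating disc. In case (1) that group is trivial.

Assume (iii), and let $D$ be an osculating disc. Let $L_0\subset L$ be the hull of its group, and let $L_1$ be the hull of the product of its group with $G'$. By (H2) and (iii),
$$\pi(L_0o)=\overline{\pi(D)}=\overline{\pi(D\times X')}=\pi(L_1o).$$
Lemma 2.1 gives $G'\subset L_0$, which proves the claim.

By Lemma 6.1, all the orbits $Lx_s$, $s\in\Sigma$, coincide with one complex totally geodesic submanifold $Y$. Its Zariski closure $\check Y\subset\check X$ satisfies $\check Y\cap X=Y$. The osculating discs lie in $Y$, so their endpoints $\phi(s)$ lie in $\check Y$.

A proper complex analytic subset of $Z$ cannot contain the real hypersurface $\Sigma$. Hence $\phi(Z)\subset\check Y$ and $\phi(\Omega)\subset Y$. Theorem A now gives
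$$\overline{\pi\phi(\Omega)}=\pi(Y)=\operatorname{Cl}(s)\qquad(s\in\Sigma).\tag{6.1}$$
This is a geodesic subvariety, because $\Gamma\cap L$ is a lattice in $L$.

**Proof of (i)⇒(ii)⇒(iii).** The first implication is trivial. Assume (ii). Let $D$ be a disc, and let $e_1,\dots,e_m$ be a basis of $P_0$. Consider the rational curve
$$\phi_\epsilon(z)=zb+\epsilon\sum_{j=1}^m z^{j+1}e_j.$$
For small $\epsilon>0$, (D4) shows that $\Omega=\phi_\epsilon^{-1}(X)$ is the unit disc, and that $\phi_\epsilon(\Omega)$ lies within Bergman distance $O(\epsilon)$ of $D$.

By (ii), the closure of $\pi\phi_\epsilon(\Omega)$ is some $\pi(Y)$. One translate $\gamma Y$ contains uncountably many points of $\phi_\epsilon(\Omega)$, and hence all of them. This translate passes through $o$, so it is a linear section of $X$. The curve spans $\mathbb Cb\oplus P_0$, so $\gamma Y\supset D\times X'$.

Thus $\pi(D\times X')$ lies within $O(\epsilon)$ of $\pi(D)$. Letting $\epsilon\to0$, we see that $\overline{\pi(D)}$ contains the image of every parallel disc. By symmetry, (iii) holds.

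**Balls.** Here $X'$ is always a point, so (iii) holds.

In the next two cases we use the arithmetic description of hulls: they come from $\mathbb Q$-subgroups whose radical is unipotent [UY, §4].

**Division algebras.** Let $\mathcal B$ be a central division algebra of odd prime degree $p$ over an imaginary quadratic field $k$, with an involution of the second kind. Let $\mathbf G=\mathrm{SU}(\mathcal B)$. This group is anisotropic, so the hull of the group of a disc comes from a nontrivial semisimple $\mathbb Q$-subgroup $\mathbf H$.

A maximal torus of $\mathbf H_k$ lies in the norm-one torus of a field $K\subset\mathcal B$ of degree $p$ over $k$. The Galois action on the $p$ embeddings of $K$ contains a $p$-cycle. So the rational character space of the norm-one torus is irreducible, and the two tori coincide. The roots of $\mathbf H$ then define a Galois-invariant partition of the $p$ embeddings, with some block of size greater than one. Since $p$ is prime, there is only one block. Thus $\mathbf H=\mathbf G$, and every disc has dense image.

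**Hilbert modular varieties.** Suppose $k$ has no intermediate subfield. A disc that is nonconstant in every coordinate has no other parallel disc. So consider a disc that is constant in some coordinate.

The Lie algebra of the hull of its group is $\mathfrak h\otimes\mathbb R$, for a $\mathbb Q$-subalgebra $\mathfrak h\subset\mathfrak{sl}_2(k)$. It surjects onto one simple factor, and hence onto all of them by Galois conjugation. By Goursat's lemma, $\mathfrak h\otimes\overline{\mathbb Q}$ is a product of diagonal copies of $\mathfrak{sl}_2$, indexed by a Galois-invariant partition of the embeddings of $k$. Such partitions correspond to subfields. There is more than one block, because the disc has a constant coordinate. So all blocks are singletons, and the disc has dense image. The same applies to its parallels, which gives (iii).

Conversely, suppose $\mathbb Q\subsetneq k_0\subsetneq k$. Take the disc with coordinate $z$ at the embeddings above one embedding of $k_0$, and coordinate $i$ elsewhere. Its image lies in the Hilbert modular subvariety of $k_0$. The union of its parallels contains a full factor $\mathbb H$, so has dense image. Thus (iii) fails.

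**Siegel modular varieties.** For $g\ge2$, the parallel discs $\mathbb H\times\{\tau\}$, $\tau\in\mathbb H_{g-1}$, have closed images in $\mathcal A_g$ that vary with $\tau$. Thus (iii) fails. ∎

## 7. Proof of Theorem D

We use the Ax–Schanuel theorem of Mok–Pila–Tsimerman [MPT, Theorem 1.1]:

> If $V'\subset\check X\times S$ is algebraic, then every irreducible component of $V'\cap\operatorname{graph}(\pi)$ of dimension greater than $\dim V'-n$ projects into a proper weakly special subvariety of $S$.

Call $w\in S$ *generic* if it lies in none of the countably many proper special subvarieties. Since the group is $\mathbb Q$-simple, a proper weakly special subvariety of positive dimension lies in a proper special subvariety. So it contains no generic point.

Let $(\phi,\psi):Z\to V$ be a resolution, and put $m=\dim V$. By freeness, $\phi(Z)$ meets $X$ and is dense in a projective variety of positive dimension. So $\phi$ exits $X$. Take $\Omega=\phi^{-1}(X)$.

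In both cases there is a regular boundary component $\Sigma$ on which $\operatorname{Cl}(s)=S$. In case (b) this is Theorem A. In case (a), the set (6.1) is weakly special and Zariski dense, so it equals $S$.

The preimage under $\psi$ of a proper special subvariety is a proper complex analytic subset of $Z$. It is therefore nowhere dense in $\Sigma$. By Baire's theorem, the points $s\in\Sigma$ with $\psi(s)$ generic are dense in $\Sigma$. Their images are Zariski dense in $V$. It thus suffices to show that, for each such $s$, the point $(\phi(s),\psi(s))$ is a limit of points of $V\cap\operatorname{graph}(\pi)$.

Write $\psi(s)=\pi(x)$. Since $\operatorname{Cl}(s)=S$, there are $z_k\to s$ in $\Omega$ and $\gamma_k\in\Gamma$ with $\gamma_k\phi(z_k)\to x$. Put $V_k=(\gamma_k\times\mathrm{id})V$.

The closures of the $V_k$ in $\check X\times\overline S$, where $\overline S$ is the Baily–Borel compactification, all have the same degree. By compactness of the Chow variety, a subsequence converges in the Hausdorff topology to an algebraic set $V_\infty$ of dimension $m$.

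Let $\widetilde V_k$ and $\widetilde V_\infty$ be the preimages in $X\times X$. There are points $v_k\in\widetilde V_k$ tending to $(x,x)$, so $(x,x)\in\widetilde V_\infty$. Since $\pi(x)$ is generic, Ax–Schanuel shows that $\widetilde V_\infty$ meets the diagonal in dimension at most $m-n$ at $(x,x)$. We can therefore choose affine functions $\lambda_j$ such that
$$\Phi(x_1,x_2)=(x_1-x_2,\lambda_1,\dots,\lambda_{m-n})\in\mathbb C^m$$
has an isolated zero on $\widetilde V_\infty$ at $(x,x)$.

Let $O$ be an arbitrarily small ball around $(x,x)$. There is $\delta>0$ with $|\Phi|>2\delta$ on $\widetilde V_\infty\cap\partial O$. For large $k$, we then have $|\Phi|>\delta$ on $\widetilde V_k\cap\partial O$. Consequently
$$\Phi:\widetilde V_k\cap O\cap\{|\Phi|<\delta\}\longrightarrow\{\xi\in\mathbb C^m:|\xi|<\delta\}$$
is proper. Its fibres are compact analytic subsets of a ball, so they are finite. Its source has pure dimension $m$ and contains $v_k$. By the proper mapping theorem, it is surjective.

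So $\widetilde V_k\cap O$ contains a diagonal point $(x_k,x_k)$. This means that
$$(\gamma_k^{-1}x_k,\pi(x_k))\in V\cap\operatorname{graph}(\pi).$$
As $O$ shrinks and $k$ grows, $\pi(x_k)\to\psi(s)$ and $d(\gamma_k^{-1}x_k,\phi(z_k))\to0$. On a bounded domain, the Euclidean distance is at most a constant times the Bergman distance. So these points converge to $(\phi(s),\psi(s))$. ∎

## 8. Two examples

### Siegel space

Let $X=\mathbb H_g$, and identify $\mathfrak{sp}_{2g}(\mathbb R)$ with $\operatorname{Sym}^2\mathbb R^{2g}$. For $\tau=P+iY$, the element $J_\tau$ is a constant multiple of
$$\begin{pmatrix}Y+PY^{-1}P&PY^{-1}\\Y^{-1}P&Y^{-1}\end{pmatrix}.$$
Suppose that along $\Sigma$ the matrix $\operatorname{Im}\phi(s)$ has one-dimensional kernel $\mathbb R\xi(s)$. The formula gives
$$\nu(s)=\mathbb R\,\ell(s)^2,\qquad \ell(s)=(\phi(s)\xi(s),\xi(s))\in\mathbb R^{2g}.$$

Let $W$ be the span of the vectors $\ell(s)$. Then $\operatorname{Lie}M=\operatorname{Sym}^2W$. Indeed, $[v^2,w^2]$ is a nonzero constant times $\omega(v,w)vw$, where $\omega$ is the symplectic form. The group $M$ is nonabelian by Lemma 4.1, so $\omega(\ell(s),\ell(s'))$ is not identically zero. By analyticity, $W$ has a basis of vectors $\ell(s_i)$ with all pairings between distinct members nonzero. Their squares and the brackets of their squares span $\operatorname{Sym}^2W$.

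In particular, *if the vectors $\ell(s)$ span $\mathbb R^{2g}$, then the image is dense in $\mathcal A_g$.*

**Example 1: a closure that has interior but is not everything.** Let
$$\tau(z)=\begin{pmatrix}z-1/z&z\\z&z+2i-1/(z+i)\end{pmatrix}.$$
Then $\tau(z)\in\mathbb H_2$ exactly when $z\in\mathbb H$, and in that case $\operatorname{Im}\tau(z)\ge\operatorname{diag}(0,2)$.

Put $q(\tau)=1/((\operatorname{Im}\tau)^{-1})_{22}$. Then $q\ge2$ on the curve. The number $1/q$ is the squared length of a period of the polarized abelian surface attached to $\tau$. For $\tau=iI$, all nonzero periods have squared length at least $1$. The length of a shortest period is continuous on $\mathcal A_2$, so $\pi\tau(\mathbb H)$ is not dense.

The points $t>0$ are regular, with $\ell(t)=(t-1/t,\,t,\,1,\,0)$. These vectors span the symplectic orthogonal of $e=(0,1,0,0)$. So $M$ is the stabilizer of $e$. It is defined over $\mathbb Q$, so $L=M$. Its orbits in $\mathbb H_2$ are the level sets of $q$. This is because $1/q(g\cdot iI)$ is the squared Euclidean norm of $g^{-1}e$, and $\mathrm U(2)$ is transitive on spheres. Theorem A gives
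$$\operatorname{Cl}(t)=\pi\Big\{q=2+\frac1{1+t^2}\Big\}.$$
Hence the closure of $\pi\tau(\mathbb H)$ contains the open set $\pi\{2<q<3\}$. In particular, the image is Zariski dense.

### Irregular boundary points

**Example 2: a fractal closure.** Choose a convex cocompact Schottky subgroup of $\mathrm{SL}_2(\mathbb Z)$ whose limit set $\Lambda$ has Hausdorff and box dimension $\delta\in(0,\frac12)$. Its geodesic flow is topologically transitive on its nonwandering set. Choose $g\in\mathrm{SL}_2(\mathbb R)$ so that the geodesic $g(i\mathbb R_+)$ gives a dense orbit in that set.

Then $K=\overline{j(g(i\mathbb R_+))}$ is the image under $j$ of the union of all geodesics with both endpoints in $\Lambda$. Fixing one endpoint gives $\dim_HK\ge1+\delta$. Parametrizing by both endpoints gives $\dim_HK\le1+2\delta$.

Let $\phi(z)=(z,g(iz))$, so that $\Omega=\{0<\arg z<\pi/2\}$. Let $A=(j\times j)(\phi(\Omega))$. We claim that
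$$\mathbb C\times K\ \subset\ \overline A\ \subset\ A\cup(\mathbb C\times K)\cup(j(i\mathbb R_+)\times\mathbb C).$$
The first inclusion holds because $j$ takes every value near every positive real number.

For the second, let $z_k$ leave all compact subsets of $\Omega$, with convergent images. If $\arg z_k\to0$, then $iz_k$ approaches the geodesic $i\mathbb R_+$ in the hyperbolic metric, so the limit lies in $\mathbb C\times K$. Otherwise we may assume that $\arg z_k$ is bounded away from $0$. Boundedness of $j(z_k)$ then keeps $z_k$ away from $0$ and $\infty$. So a subsequence tends to a point of $i\mathbb R_+$. This proves the claim.

Therefore $\dim_H\overline A=2+\dim_HK$ lies strictly between $3$ and $4$. The regular boundary points contribute a set of dimension $3$. The fractal part comes from the two irregular points $0$ and $\infty$.
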